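\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\hex}{h_{\mathrm{ex}}}
\newcommand{\lep}{|\log\ep|}
\newcommand{\uu}{\mathsf u}
\newcommand{\A}{\mathsf A}
\newcommand{\M}{\mathsf M}
\newcommand{\E}{\mathcal E}
\newcommand{\PP}{\mathcal P}
\newcommand{\BB}{\mathcal B}
\newcommand{\mm}{\mathfrak m}
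\newcommand{\QL}{Q^{\mathrm L}}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\Hd}{\dot H^1_{\diver=0}}
\newcommand{\err}{\mathrm{err}}
\newcommand{\step}[2]{\par\medskip\noindent\textbf{Step #1. #2.}\ }

\title[The Bean--Livingston barrier in three dimensions]{The Bean--Livingston barrier and the critical nucleus in the three-dimensional Ginzburg--Landau model with pinning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Above the first critical field, the Meissner state of a type-II superconductor is separated from the states of lower energy by a barrier. We compute this barrier to leading order in the three-dimensional Ginzburg--Landau model with a smooth pinning term. The result holds for all applied fields from $\hex\gg\lep$ up to any fixed fraction of the predicted superheating field, which is of order $\ep^{-1}$. The barrier is $\ep$ times the least action of a Gross--Pitaevskii traveling wave whose speed is set by the local Meissner current, weighted by the local amplitude, halved at the boundary, and minimized over the sample. For $\hex\ll\ep^{-1}$ this is an explicit constant times $\hex^{-1}\log^2(\ep\hex)$. For fields of order $\ep^{-1}$ we also construct a critical nucleus: a solution at the height of the barrier, to leading order, whose blow-up is a least-action traveling wave. Near the superheating field the barrier vanishes according to a square-root law and the nucleus has no vortex.
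\end{abstract}
\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

A superconductor screens a weak magnetic field from its interior. This is the Meissner state. Let $\ep$ be the inverse of the Ginzburg--Landau parameter. Once the intensity $\hex$ of the field passes the first critical field, of order $\lep$, some configurations with vortex lines have less energy. The Meissner state nevertheless survives as a local minimizer, and it is expected to do so up to a superheating field of order $\ep^{-1}$. Bean and Livingston \cite{BL} explained this by an energy barrier that opposes the entry of vortices.

Local minimality does not tell how robust a metastable state is. That is measured by the height of the barrier, the least energy that must be supplied in order to reach a state of lower energy. In physics this height is the activation energy for vortex entry, and the saddle point on top of the barrier is called the critical nucleus. In this paper we determine the height and identify a nucleus.

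\subsection{The model}

Let $\Omega\subset\R^3$ be a smooth, bounded, simply connected domain with outer normal $\nu$. We consider
\begin{equation}\label{GL}
GL_\ep(\uu,\A)=\frac12\int_\Omega\Big(|\nabla_\A\uu|^2+\frac1{2\ep^2}(a-|\uu|^2)^2\Big)+\frac12\int_{\R^3}|\curl\A-\hex H_0|^2,
\end{equation}
where $\nabla_\A=\nabla-i\A$. The pinning term $a\in C^\infty(\Ob)$ does not depend on $\ep$ and satisfies $0<b\le a\le1$. The applied field is $H_0=\curl A_0$ with $A_0\in C^\infty(\R^3,\R^3)$, and $H_0\not\equiv0$ in $\Omega$.

Configurations belong to $H^1(\Omega,\C)\times[\hex A_0+H_{\curl}]$, where $H_{\curl}$ consists of the fields in $H^1_{\rm loc}(\R^3,\R^3)$ with square integrable curl. Continuity refers to the $H^1(\Omega)$ norms of $\uu$ and $\A$ and to the $L^2(\R^3)$ norm of the curl. We denote by $\Hd$ the space of divergence-free fields in $L^6(\R^3)$ with gradient in $L^2(\R^3)$. Every field in $H_{\curl}$ differs from an element of $\Hd$ by a gradient. The energy and the quantities
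\[
j(\uu,\A)=(i\uu,\nabla_\A\uu),\qquad \mu(\uu,\A)=\curl\big(j(\uu,\A)+\A\big)
\]
are invariant under the gauge changes $(\uu,\A)\mapsto(\uu e^{i\phi},\A+\nabla\phi)$. Here $(\cdot,\cdot)$ is the real scalar product of $\C$.

\subsection{Historical background}

Stable vortexless solutions far above the first critical field were constructed in two dimensions by Serfaty \cite{Ser} and, with pinning, by D\'iaz-Vera and Rom\'an \cite{DR}. The three-dimensional results are due to Rom\'an. They cover $\hex=o(\ep^{-1/3})$ without pinning \cite{RomCMP}, and $\hex\le\ep^{-\alpha}$ with $\alpha<1/4$ for a class of rough pinning terms \cite{Rom26}. The latter paper is our starting point. Its argument traps the solution in a set where a free energy is less than $\ep$, and does not determine the depth of the well.

For fields of order $\ep^{-1}$, Chapman \cite{Cha} formally derived a nonlinear London equation and identified the superheating field with its loss of ellipticity. This equation was studied in \cite{BBC,BP}. Convergence of Meissner solutions to it was proved by Bonnet, Chapman and Monneau \cite{BCM} in the plane, and by Pan \cite{Pan} for a boundary value problem in three dimensions.

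The barrier has mostly been studied in physics. In three dimensions the usual picture is a vortex loop that grows from the surface. It goes back to Galaiko \cite{Gal}, and it parallels the vortex ring of Langer and Fisher \cite{LF} in superfluids. Such computations prescribe the shape of the nucleus. For two-dimensional films near the depairing current, Vodolazov \cite{Vod} found vortex-free saddle points numerically, and Skvortsov and Polkin \cite{SP} described them by a solitary wave, with half of the barrier at an edge. We are not aware of a published rigorous determination of the barrier in three dimensions, even for $a\equiv1$.

Our answer involves the traveling waves of the Gross--Pitaevskii equation found by Jones and Roberts \cite{JR}. In $\R^3$, slow waves were constructed as vortex rings in \cite{BOS}. Mari\c s \cite{Mar} obtained least-action waves at all subsonic speeds, and Chiron and Mari\c s \cite{CM} described their transonic limit. The closest precedent for our nucleus is the work of Lin and Wei \cite{LW} on a planar superfluid passing an obstacle. They glued traveling waves, by a perturbation method, to a vortex-free flow near the boundary.

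\subsection{Main results}

We write $t=\ep\hex$. Chapman's equation is
\begin{equation}\label{limit}
\curl(\curl Q-tH_0)+\chi_\Omega(a-|Q|^2)Q=0\quad\text{in }\R^3,\qquad Q\in tA_0+H_{\curl}.
\end{equation}
A solution is \emph{subsonic} if it is continuous on $\Ob$ and $3|Q|^2<a$ there. Let $[0,t_*)$ be the largest interval of this form on which a subsonic solution $Q_t$ exists, and set
\[
f_t=\sqrt{a-|Q_t|^2},\qquad q_t=|Q_t|/f_t<1/\sqrt2 .
\]
By Proposition~\ref{prop:limit}, $0<t_*<\infty$, $Q_t$ is unique in $\Omega$, and $\max q_t\to1/\sqrt2$ as $t\to t_*$. Thus $t_*/\ep$ is the superheating field predicted in \cite{Cha}. We denote by $\QL$ the solution of the linear London equation $\curl(\curl\QL-H_0)+\chi_\Omega a\QL=0$.

Similarly, a critical point of $GL_\ep$ is \emph{subsonic} if $2\ep^2|j(\uu,\A)|^2<|\uu|^6$ on $\Ob$. Up to gauge there is at most one (Lemma~\ref{lem:unique}). We call it the \emph{Meissner solution} and denote it by $(\uu^0,\A^0)$. Its \emph{barrier} is
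\[
\Delta_\ep=\inf_\gamma\max_\gamma GL_\ep-GL_\ep(\uu^0,\A^0),
\]
where $\gamma$ ranges over all continuous paths from $(\uu^0,\A^0)$ to a configuration of strictly lower energy.

The Gross--Pitaevskii traveling waves of speed $2q$ are the solutions of
\begin{equation}\label{TW}
\Delta U-2iq\,\partial_1U+(1-|U|^2)U=0\quad\text{in }\R^3
\end{equation}
with finite energy
\[
E(U)=\int_{\R^3}e(U),\qquad e(U)=\tfrac12|\nabla U|^2+\tfrac14(1-|U|^2)^2 .
\]
They are critical points of the action $S_q=E-qP$, where $P(U)=\int(iU,\partial_1U)$ is understood as in Section~\ref{sec:TW}. For $0<q<1/\sqrt2$, let $\sigma(q)$ be the least action of a nonconstant traveling wave. A wave that attains it is a \emph{ground state}. We set $\sigma(0)=+\infty$ and
\begin{equation}\label{defB}
\BB(t)=\min_{x\in\Ob}\ \theta(x)\,f_t(x)\,\sigma(q_t(x)),\qquad
\theta=\begin{cases}1&\text{in }\Omega,\\ 1/2&\text{on }\partial\Omega.\end{cases}
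\end{equation}

\begin{theorem}\label{thm:barrier}
Suppose that $\hex/\lep\to\infty$ and $\limsup\ep\hex<t_*$ as $\ep\to0$. For small $\ep$ the Meissner solution exists and is a local minimizer, and
\[
\Delta_\ep=(1+o(1))\,\ep\,\BB(\ep\hex).
\]
The function $\BB$ is positive and continuous on $(0,t_*)$, and behaves as follows at the endpoints.
\begin{enumerate}
\item[\bf(a)] As $t\to0$,
\[
\BB(t)\sim\frac{\pi^2\mm}{2}\,\frac{\log^2t}{t},\qquad\text{where}\quad\mm=\min_{\Ob}\frac{\theta\,a}{|\QL|}.
\]
\item[\bf(b)] As $t\to t_*$, $\BB(t)$ tends to zero and lies between two positive multiples of $(1-2\max q_t^2)^{1/2}$.
\end{enumerate}
\end{theorem}

\begin{remark}
For $\hex=\ep^{-\alpha}$ with any $\alpha\in(0,1)$, the theorem gives
\[
\Delta_\ep\sim\tfrac12\pi^2\mm\,(1-\alpha)^2\,\ep^\alpha\lep^2 .
\]
If $a\equiv1$, $H_0$ is a constant unit vector and $\Omega$ is a ball of radius $R$, then $|\QL|$ attains its maximum $\frac32(\coth R-1/R)$ on the equator. Hence
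\[
\Delta_\ep\sim\frac{\pi^2\log^2(\ep\hex)}{6(\coth R-1/R)\,\hex}\qquad\text{for }\lep\ll\hex\ll\ep^{-1}.
\]
This is the barrier met by a growing semicircular vortex. The theorem says that no other path is better to leading order.
\end{remark}

The second result describes the nucleus.

\begin{theorem}\label{thm:nucleus}
Suppose that $\ep\hex\to t_0\in(0,t_*)$. For small $\ep$ there is a critical point $(\uu,\A)$ of $GL_\ep$ with
\[
GL_\ep(\uu,\A)-GL_\ep(\uu^0,\A^0)=(1+o(1))\Delta_\ep
\]
and with the following property. Along a subsequence of any sequence $\ep\to0$, there are a minimum point $x_0$ of \eqref{defB} for $t=t_0$, points $x_\ep\to x_0$, a rotation $O$ with $Oe_1=Q_{t_0}(x_0)/|Q_{t_0}(x_0)|$, and a ground state $U$ for $q=q_{t_0}(x_0)$, such that the following hold with $z=f_{t_0}(x_0)O^{-1}(x-x_\ep)/\ep$.
\begin{enumerate}
\item[\bf(a)] $|\uu(x)|-f_{t_0}(x)|U(z)|\to0$ uniformly in $\Omega$.
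\item[\bf(b)] In a suitable gauge, $\ep\A\to Q_{t_0}$ uniformly in $\Omega$, and $\uu(x)-f_{t_0}(x_0)U(z)\to0$ uniformly for $x\in\Omega$ with $z$ bounded.
\item[\bf(c)] If $x_0\in\partial\Omega$, then $x_\ep\in\partial\Omega$, $Oe_3=-\nu(x_0)$, and $U$ is even in $z_3$. The sample then contains exactly half of the wave.
\end{enumerate}
\end{theorem}

\begin{remark}
If $t_0$ is close to $t_*$, then $\sigma(q_{t_0}(x_0))$ is small, so $q_{t_0}(x_0)$ is close to $1/\sqrt2$. By Theorem~\ref{thm:GP}(iv) below, $|U|\ge1/2$. The nucleus is then a second solution without vortices.
\end{remark}

\begin{remark}
Our pinning term is more regular than the one in \cite{Rom26}. We do not treat $\hex=O(\lep)$, where the nucleus should be as large as the sample. We prove nothing for $t\ge t_*$.
\end{remark}

The main difficulty is the lower bound, which concerns arbitrary paths. We write the excess energy as a weighted Gross--Pitaevskii action. We then cut any configuration of moderate energy into maps defined on all of $\R^3$, with an error that does not depend on the number of pieces. For $t$ of order one, the well is bounded by a level set of the kinetic energy transverse to the current. This adapts to a variable flow the constraint used in \cite{Mar}. For small $t$ we use instead a sharp isoperimetric inequality for the vorticity.

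%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We first study \eqref{limit} and split the energy around an approximate Meissner solution. We then collect the facts that we need on traveling waves.

\subsection{The limiting problem}

Let $\M$ be a symmetric positive definite matrix field and $G$ a vector field, both in $C^{k,\gamma}(\Ob)$ with $k\ge0$ and $0<\gamma<1$. By the Lax--Milgram lemma,
\begin{equation}\label{linear}
\curl(\curl Q-tH_0)+\chi_\Omega(\M Q+G)=0\quad\text{in }\R^3
\end{equation}
has a weak solution $Q=tA_0+Z+\nabla\phi$ with $Z\in\Hd$. It is unique up to the values of $\nabla\phi$ outside $\Omega$. The field $Z$ solves $\Delta Z=\chi_\Omega(\M Q+G)$, and $\phi$ solves the conormal problem $\diver(\M Q+G)=0$, $(\M Q+G)\cdot\nu=0$. Alternating the classical estimates for volume potentials with the Schauder estimates gives
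\begin{equation}\label{schauder}
\|Q\|_{C^{k,\gamma}(\Ob)}\le C\big(|t|+\|G\|_{C^{k,\gamma}(\Ob)}\big).
\end{equation}
Here $C$ depends on $\M$ only through its norm and its least eigenvalue. When the data are smooth we extend $\phi$ smoothly to $\R^3$.

\begin{prop}\label{prop:limit}
We have $0<t_*<\infty$. The subsonic solution $Q_t$ is unique in $\Omega$, and $t\mapsto Q_t$ is smooth from $[0,t_*)$ to every $C^k(\Ob)$. Moreover $Q_t=t\QL+O(t^3)$ as $t\to0$, and $\max q_t\to1/\sqrt2$ as $t\to t_*$.
\end{prop}

\begin{proof}
The Jacobian matrix of $Q\mapsto(a-|Q|^2)Q$ is $\M=(a-|Q|^2)\mathrm{Id}-2Q\otimes Q$. It is positive definite on the ball $3|Q|^2<a$. Testing the difference of two equations with the difference of the solutions gives uniqueness.

Write a subsonic solution as $tA_0+Z+\nabla\phi$. Since $|Q|\le1$ in $\Omega$, the field $Z$ is bounded in $W^{2,p}_{\rm loc}$ for all $p<\infty$, independently of $t$. As $tH_0=\curl(Q-Z)$ and $H_0\not\equiv0$ in $\Omega$, this bounds $t$.

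Suppose that $3|Q|^2\le a-\de$. After a modification of the nonlinearity outside this range, $\phi$ solves a uniformly elliptic quasilinear conormal problem. It is therefore bounded in some $C^{1,\gamma}(\Ob)$ by \cite[Theorem 2]{Lie}. A Schauder bootstrap then bounds $Q$ in every $C^k(\Ob)$ in terms of $\de$.

By \eqref{schauder} and the implicit function theorem, each subsonic solution lies on a smooth local branch. Starting from $Q_0=0$ gives $t_*>0$. If $\max q_t$ stayed away from $1/\sqrt2$ along a sequence $t\to t_*$, our bounds would give a subsonic solution at $t_*$, and the branch would continue past $t_*$. Finally, $Q_t-t\QL=O(t^3)$ follows from \eqref{schauder} with $\M=a\,\mathrm{Id}$ and $G=-|Q_t|^2Q_t$.
\end{proof}

From now on $\ep$ is small and $\ep\le t\le t_1$, where $t_1<t_*$ is fixed. Constants $C,c>0$ depend only on $\Omega$, $a$, $A_0$ and $t_1$, unless we say otherwise.

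\subsection{Energy splitting}

The function $f_t$ need not satisfy the Neumann condition. The resulting boundary layer has energy of order $\ep$, comparable to the barrier, so we include it in the reference configuration.

\begin{lemma}\label{lem:ref}
There are a function $f$ and a field $Q\in tA_0+H_{\curl}$, both smooth on $\Ob$ and depending on $\ep$ and $t$, such that $\partial_\nu f=0$ and
\begin{gather}
\curl(\curl Q-tH_0)+\chi_\Omega f^2Q=0\quad\text{in }\R^3,\label{london}\\
\|f-f_t\|_{L^\infty}\le C\ep,\qquad\|\nabla f\|_{L^\infty}\le C,\qquad\|Q-Q_t\|_{C^{0,1/2}(\Ob)}\le Ct\sqrt\ep.\label{close}
\end{gather}
The residual $\Xi=-\ep^2\Delta f-f(a-f^2-|Q|^2)$ satisfies $\|\Xi\|_{L^2(\Omega)}\le C\ep^2$ and $\|\Xi\|_{L^\infty}\le C\sqrt\ep$.
\end{lemma}

\begin{proof}
Let $d$ be smooth, positive in $\Omega$, and equal to $\dist(\cdot,\partial\Omega)$ in a collar of $\partial\Omega$. Let $p$ be smooth and supported in the collar, with $\partial_\nu p=0$ and $p=-\partial_\nu f_t/(\sqrt2f_t)$ on $\partial\Omega$. Set
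\[
f=f_t+\ep f^1,\qquad f^1=p\,e^{-\sqrt2f_td/\ep}.
\]
Then $\partial_\nu f=0$. Since $|\nabla(f_td)|^2=f_t^2+O(d)$, we have $\ep^2\Delta f^1=2f_t^2f^1+O(\ep)$. Define $Q$ by \eqref{london}. Using $a=f_t^2+|Q_t|^2$, we find
\[
\Xi=f\,(|Q|^2-|Q_t|^2)+O(\ep^2).
\]
The difference $Q-Q_t=Z+\nabla\phi$ solves \eqref{linear} with zero applied field, $\M=f^2\mathrm{Id}$ and $G=(f^2-f_t^2)Q_t$. As $|G|\le Ct\ep$ and $|\nabla G|\le Ct$, estimate \eqref{schauder} gives \eqref{close}.

Since $Q_t\cdot\nu=0$, we have $G\cdot\nu=0$ and $Q_t\cdot\nabla d=O(d)$. Therefore $|G|+|\diver G|\le C\ep e^{-cd/\ep}$. The trace inequality on the level sets of $d$ gives $\int_\Omega e^{-cd/\ep}|g|\le C\ep\|g\|_{H^1(\Omega)}$ for every $g$. Testing the equation with $Z+\nabla\phi$, where $\phi$ has mean zero in $\Omega$, we obtain
\[
\int_{\R^3}|\nabla Z|^2+\int_\Omega f^2|Z+\nabla\phi|^2=\int_\Omega(\phi\diver G-G\cdot Z)\le C\ep^2\big(\|Z\|_{H^1(\Omega)}+\|\phi\|_{H^1(\Omega)}\big).
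\]
Hence $\|Q-Q_t\|_{L^2(\Omega)}\le C\ep^2$, which completes the proof.
\end{proof}

We now pass to the variable $y=x/\ep\in D:=\Omega/\ep$. A function of $x$ is regarded as a function of $y$ without change of notation. Put
\[
W=f^2Q,\qquad q=|Q|/f,\qquad \mathbf e=Q/|Q|\quad(\mathbf e=0\text{ where }Q=0).
\]
By \eqref{london} and \eqref{close}, $W$ is divergence-free in $D$ and tangent to $\partial D$, and
\begin{equation}\label{Wbounds}
|W|=f^3q\le Ct,\qquad|W(y)-W(y')|\le Ct\,(\ep|y-y'|)^{1/2}.
\end{equation}
Following the idea of Lassoued and Mironescu \cite{LM}, we write configurations as
\[
\uu(x)=f(x)\,v(y),\qquad\A(x)=\ep^{-1}\big(Q(x)+A(y)\big).
\]

\begin{prop}[Energy splitting]\label{prop:split}
We have $GL_\ep(\uu,\A)=GL_\ep(f,Q/\ep)+\ep I(v,A)$, where $I=\E-\PP+\mathcal R$ and
\begin{align*}
\E(v,A)&=\int_D\Big(\frac{f^2}2|\nabla_Av|^2+\frac{f^4}4(1-|v|^2)^2\Big)+\frac1{2\ep^2}\int_{\R^3}|\curl A|^2,\\
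\PP(v,A)&=\int_DW\cdot\big(j(v,A)+A\big),\qquad\mathcal R(v)=\frac12\int_D\Xi f\,(|v|^2-1).
\end{align*}
Moreover $|\mathcal R|\le C\sqrt{\ep\E}$.
\end{prop}

\begin{proof}
In the variable $y$,
\[
|\nabla_{Q+A}(fv)|^2=f^2|\nabla_Av|^2-2W\cdot j(v,A)+f^2|Q|^2|v|^2+\nabla f\cdot\nabla(f|v|^2).
\]
Integrate the last term by parts and expand $(a-f^2|v|^2)^2$ around $|v|=1$. The terms linear in $|v|^2-1$ add up to $\mathcal R$. By \eqref{london}, the cross term of the magnetic energy contributes $-\int_DW\cdot A$. Finally $\|\Xi\|_{L^2(D)}\le C\sqrt\ep$.
\end{proof}

These functionals are gauge invariant, and we always estimate them in the gauge $A\in\Hd$. All configurations that we estimate satisfy $\E\le\ep^{-2}$, so that $\|v\|_{L^3(D)}\le C/\ep$. The Sobolev and H\"older inequalities then give
\begin{equation}\label{Abounds}
\|\nabla A\|_{L^2}+\|A\|_{L^6}\le C\ep\sqrt\E,\qquad\|A\|_{L^2(D)}+\|\nabla v\|_{L^2(D)}\le C\sqrt\E.
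\end{equation}

Since $t_1<t_*$, we can fix $\eta\in(0,\frac12)$ and $s_0>1$ such that
\begin{equation}\label{scond}
\sqrt2\,s\max q\le1-\eta
\end{equation}
holds for $1\le s\le s_0$. If $t\to0$, it holds for any fixed $s$. Under \eqref{scond}, Young's inequality gives
\begin{equation}\label{pointwise}
s\,|W\cdot g|\,|\rho^2-1|\le\frac{f^2}2\rho^2(g\cdot\mathbf e)^2+\frac{f^4}4(1-\rho^2)^2\qquad\text{for }\rho\ge1-\eta,\ g\in\R^3 .
\end{equation}
We apply this with $\rho=|v|$ and $g=j(v,A)/\rho^2$. Where $v=\rho e^{i\psi}$, we have $g=\nabla\psi-A$ and
\begin{equation}\label{jminus}
j(v,A)+A-\nabla\psi=(\rho^2-1)g .
\end{equation}
We write $c_0=1-1/s_0$.

\subsection{Traveling waves}\label{sec:TW}

For $z=(z_1,z')\in\R\times\R^2$, set $E_\perp(w)=\frac12\int|\nabla'w|^2$ and $E_\parallel=E-E_\perp$. The momentum $P$ is defined on all finite energy maps in \cite[Section 2]{Mar}, with the opposite sign. Suppose that outside some ball $w$ is bounded, $|w|\ge\frac12$ and $w=|w|e^{i\psi}$, where $\psi\in H^1_{\rm loc}(\R^3)$. Then
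\[
P(w)=\int_{\R^3}\big((iw,\partial_1w)-\partial_1\psi\big).
\]
The dilations $w_{\la,m}(z)=w(z_1/\la,z'/m)$ multiply $E_\perp$, $\int|\partial_1w|^2$, $\int(1-|w|^2)^2$ and $P$ by $\la$, $m^2/\la$, $\la m^2$ and $m^2$, respectively.

\begin{known}[\cite{BGS,Mar08,Mar,CM}]\label{thm:GP}\leavevmode
\begin{enumerate}
\item[(i)] $P$ is bounded on sets of bounded energy. If $w,\tilde w$ have finite energy and $w-\tilde w\in H^1$, then $P(w)-P(\tilde w)=\int(i(w-\tilde w),\partial_1(w+\tilde w))$.
\item[(ii)] For $0\le q<1/\sqrt2$, a finite energy solution of \eqref{TW} is smooth with bounded derivatives. It satisfies $|U|\le2$, $|U|\to1$ at infinity, and
\[
E_\parallel(U)=qP(U),\qquad E(U)=\int|\partial_1U|^2 .
\]
In particular $S_q(U)=E_\perp(U)$, and $U$ is constant if $q=0$.
\item[(iii)] For $0<q<1/\sqrt2$ there is a ground state that is symmetric about the $z_1$ axis, and
\[
0<\sigma(q)=\min\{E_\perp(w): w\text{ is nonconstant},\ E(w)<\infty,\ E_\parallel(w)=qP(w)\}.
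\]
\item[(iv)] As $q\to1/\sqrt2$, the ratio $\sigma(q)/\sqrt{1-2q^2}$ has a finite positive limit, and all ground states eventually satisfy $|U|\ge\frac12$.
\end{enumerate}
\end{known}

Items (i) and (iii) are from \cite{Mar}, the identities in (ii) are \cite[Proposition 4.1]{Mar08}, and (iv) is \cite[Theorem 6]{CM}. In the next lemma, the monotonicity is in \cite{CM}, and an energy bound related to (b) is in \cite{BR}. We give direct proofs.

\begin{lemma}\label{lem:sigma}\leavevmode
\begin{enumerate}
\item[(a)] If $E(w)<\infty$ and $E_\perp(w)\le\sigma(q)$, then $qP(w)\le E_\parallel(w)$.
\item[(b)] Ground states have bounded energy when $q$ stays in a compact subset of $(0,1/\sqrt2)$.
\item[(c)] $\sigma:[0,1/\sqrt2)\to(0,\infty]$ is decreasing and continuous.
\end{enumerate}
\end{lemma}

\begin{proof}
If (a) failed, $(E_\parallel-qP)(w_{\la,1})$ would be negative at $\la=1$ and would tend to $+\infty$ as $\la\to0$. It would vanish at some $\la<1$, where $E_\perp(w_{\la,1})<\sigma(q)$. This contradicts (iii). Applying (a) with $q'>q$ to a ground state for $q$ shows that $\sigma(q')<\sigma(q)$.

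For (b), suppose that $U_n$ are ground states with $q_n\to q\in(0,1/\sqrt2)$ and $m_n^{-2}:=E_\parallel(U_n)\to\infty$. The maps $\tilde U_n=(U_n)_{1,m_n}$ have bounded energy, satisfy $E_\parallel=q_nP=1$, and solve
\[
m_n^2\Delta'\tilde U_n+\partial_1^2\tilde U_n-2iq_n\partial_1\tilde U_n+(1-|\tilde U_n|^2)\tilde U_n=0 .
\]
Let $U$ be a weak local limit of translates of $\tilde U_n$. For almost every $z'$, the map $U(\cdot,z')$ is a finite energy solution of the one-dimensional equation. It is thus a unimodular constant or the dark soliton, which is unique up to phase and translation \cite{BGS}. So the function $z'\mapsto\|1-|U(\cdot,z')|^2\|_{L^2(\R)}$ takes at most two values. It belongs to $H^1(\R^2)$, and hence vanishes. Therefore $\partial_1U=0$, and since the energy is finite, $U$ is a unimodular constant.

Let $w_n$ be a mollification of $\tilde U_n$ at a fixed scale $\tau$. By the above, $|w_n|\to1$ uniformly. Lifting $w_n$ and using Young's inequality gives $P(w_n)\le(\sqrt2+o(1))E_\parallel(w_n)$. Since $\|w_n-\tilde U_n\|_{L^2}\le C\tau$, we also have $E_\parallel(w_n)\le1+C\tau$ and, by (i), $q_nP(w_n)\ge1-C\tau$. Letting $n\to\infty$ and then $\tau\to0$ gives $1\le\sqrt2q$, which is false.

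For (c), let $U$ be a ground state for $q$, and put $k=\sigma(q)$ and $V=\frac14\int(1-|U|^2)^2$. By (ii), $\frac12\int|\partial_1U|^2=k+V$ and $qP(U)=k+2V$. Hence $E_\perp(U_{\la,m})=\la k$ and
\begin{equation}\label{dilation}
(E_\parallel-q'P)(U_{\la,m})=m^2\Big[\frac{1-\la}\la\big(k+(1-\la)V\big)+(q-q')P(U)\Big].
\end{equation}
If $1<\la<1+k/V$ and $|q-q'|$ is small, the bracket is negative, so $\sigma(q')<\la\sigma(q)$ by (a). By (b), the required smallness is locally uniform in $q$. This proves continuity on $(0,1/\sqrt2)$. Finally, dilate $U$ in $z'$ so that $E_\parallel=qP=1$. The energy is then $1+\sigma(q)$ and the momentum is $1/q$. So (i) forces $\sigma(q)\to\infty$ as $q\to0$.
\end{proof}

For $t>0$ we have $Q_t\not\equiv0$ in $\Omega$, since otherwise $\curl Q_t=tH_0$ would vanish there. Likewise $\QL\not\equiv0$. It follows that the minimum in \eqref{defB} is finite and attained, and that $\BB$ is continuous. Moreover $c\,\sigma(\max q_t)\le\BB(t)\le\sigma(\max q_t)$, with $c$ depending only on $b$. Together with Theorem~\ref{thm:GP}(iv), this proves Theorem~\ref{thm:barrier}(b).

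We shall extend maps from a ball to $\R^3$ as follows. Let $w$ be Lipschitz on $\overline B_r$, with $r\ge1$ and $\frac12\le|w|\le2$ on $\partial B_r$. Write $w=\rho e^{i\varphi}$ on $\partial B_r$, let $\bar\varphi$ be the mean of $\varphi$, and extend $\rho$ and $\varphi$ as $0$-homogeneous functions. The \emph{closure} $w^r$ equals $w$ in $B_r$, and outside $B_r$
\[
w^r=\big(1+\chi(\rho-1)\big)e^{i\bar\varphi+i\chi(\varphi-\bar\varphi)},\qquad\chi=(2-|z|/r)_+ .
\]
In $B_r$ put $\psi=\bar\varphi+(|z|/r)(\varphi-\bar\varphi)$. The Poincar\'e inequality on the sphere gives
\begin{equation}\label{closure}
\int_{\R^3\setminus B_r}e(w^r)+\int_{B_r}|\nabla\psi|^2+\Big|P(w^r)-\int_{B_r}\big((iw,\partial_1w)-\partial_1\psi\big)\Big|\le Cr\int_{\partial B_r}e(w),
\end{equation}
where only tangential derivatives are needed on the right. If $w$ is even in $z_3$, so are $w^r$ and $\psi$.

For a traveling wave $U$ there are radii $R\to\infty$ with $R\int_{\partial B_R}e(U)\to0$, which we call \emph{good}. Along good radii, $P(U^R)\to P(U)$, and each term of $E(U^R)$ converges to the corresponding term of $E(U)$.

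\subsection{Charts}\label{sec:charts}

For $y_0\in D$, let $\Phi(z)=y_0+Oz$, where $O$ is a rotation with $W(y_0)=|W(y_0)|Oe_1$. For $y_0\in\partial D$, choose $O$ so that in addition $Oe_3=-\nu(y_0)$. In the coordinates $\xi=O^{-1}(y-y_0)$, the boundary is locally a graph $\xi_3=\varphi_0(\xi_1,\xi_2)$. Set $\hat\xi=\xi-\varphi_0(\xi_1,\xi_2)e_3$ and $\Phi^{-1}(y)=|\xi|\hat\xi/|\hat\xi|$. For $r\le c/\ep$, the map $\Phi$ is then bi-Lipschitz from $B_r\cap\{z_3>0\}$ onto $B(y_0,r)\cap D$, and
\begin{equation}\label{chart}
|\Phi(z)-y_0|=|z|,\qquad|\nabla\Phi(z)-O|\le C\ep|z|.
\end{equation}
In both cases we call $\Phi$ the \emph{chart at $y_0$}. In the second case, a map of the form $w\circ\Phi$ is always extended evenly in $z_3$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Meissner solution}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Uniqueness follows from convexity, in the spirit of \cite{Ser,BCM}.

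\begin{lemma}\label{lem:unique}
Any two subsonic critical points of $GL_\ep$ are gauge equivalent.
\end{lemma}

\begin{proof}
Since $\Omega$ is simply connected, such a point has the form $(\sqrt n,Y/\ep)$ in some gauge, with $2|Y|^2<n$ on $\Ob$. Its energy is $\ep^{-2}$ times
\[
\int_\Omega\Big(\frac{\ep^2|\nabla n|^2}{8n}+\frac n2|Y|^2+\frac14(a-n)^2\Big)+\frac12\int_{\R^3}|\curl Y-tH_0|^2 .
\]
The set $\{2|Y|^2<n\}$ is convex, and so are the first and last terms. The two middle terms have Hessian $\frac12\dot n^2+2\dot n\,Y\cdot\dot Y+n|\dot Y|^2$, which is positive definite on this set. Along the segment between two critical points, the energy is therefore convex, with zero derivative at both ends. Hence the two points have the same $n$ and $Y$ in $\Omega$, and the same $\curl Y$ in $\R^3$.
\end{proof}

\begin{lemma}\label{lem:reg}
Let $(v,A)$ be critical points of $I$, with $\E$ bounded as $\ep\to0$. Then $A\to0$ uniformly, and $v$ is bounded in $W^{2,6}(B(y,1)\cap D)$ uniformly in $y$. If moreover $\sup_y\int_{B(y,1)\cap D}e(v)\to0$, then $|v|\to1$ and $\nabla v\to0$ uniformly, and the critical point is subsonic for small $\ep$.
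\end{lemma}

\begin{proof}
The maximum principle gives $|\uu|\le1$, so $|v|\le C$. The equations are
\begin{gather*}
-\Delta A=\ep^2\chi_D\big(f^2j(v,A)+(1-|v|^2)W\big),\\
-\nabla_A\cdot(f^2\nabla_Av)+2iW\cdot\nabla_Av-f^4(1-|v|^2)v+\Xi fv=0,
\end{gather*}
with $\nu\cdot\nabla_Av=0$ on $\partial D$. The first gives $\|\nabla^2A\|_{L^2}\le C\ep^2\sqrt\E$. With \eqref{Abounds}, this shows that $A\to0$ in $W^{1,6}(\R^3)$. The local $W^{2,2}$ and then $W^{2,6}$ estimates for the Neumann problem bound $v$. The convergence of $|v|$ and $\nabla v$ follows from the compactness of $W^{2,6}\subset C^1$. The subsonic condition reads $2|Q-j(v,A)/|v|^2|^2<f^2|v|^2$, and so it follows from \eqref{scond}.
\end{proof}

\begin{prop}\label{prop:meissner}
There is $c_1>0$ such that, for small $\ep$, the Meissner solution $(v^0,A^0)$ exists and minimizes $I$ on $\{\E\le c_1/t\}$. It is joined to $(1,0)$ by a path along which $\E+|I|\le C\ep$. In particular it is a local minimizer, and $-C\ep\le I(v^0,A^0)\le0$.
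\end{prop}

\begin{proof}
Let $(v,A)$ be a configuration and let $\underline v$ be the mean of $v$. The Sobolev--Poincar\'e inequality is scale invariant, so $\|v-\underline v\|_{L^6(D)}\le C\sqrt\E$. Also
\[
\big||\underline v|-1\big|\,|D|^{1/2}\le\||v|-1\|_{L^2}+\|v-\underline v\|_{L^2}\le C\ep^{-1}\sqrt\E .
\]
Thus $\|v-v_*\|_{L^6(D)}\le C\sqrt\E$ for a unimodular constant $v_*$.

Fix a real $\Psi\in C_c^\infty(\C)$ that equals the argument near the disc $\{|\cdot-1|\le\eta\}$, and put $\psi=\Psi(v/v_*)$. As $\int_DW\cdot\nabla\psi=0$,
\[
\PP=\int_DW\cdot\big(j(v,A)+A-\nabla\psi\big).
\]
By \eqref{pointwise} and \eqref{jminus}, the set $\{|v-v_*|\le\eta\}$ contributes at most $\E/s_0$ in absolute value. Elsewhere the integrand is bounded by
\[
Ct\big(|v-v_*|^3|\nabla v|+|v-v_*|^2|A|\,\big|1-|v|^2\big|\big).
\]
H\"older's inequality and \eqref{Abounds} yield
\begin{equation}\label{crude}
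|\PP|\le\E/s_0+Ct\E^2,\qquad I\ge c_0\E-Ct\E^2-C\sqrt{\ep\E}.
\end{equation}

Choose $c_1$ so that $I\ge\frac12c_0\E-C\sqrt{\ep\E}$ on $\{\E\le c_1/t\}$. This set is bounded and weakly closed in $H^1(D)\times\Hd$, and $I$ is weakly lower semicontinuous. So $I$ has a minimizer there. Since $I(1,0)=0$, the minimizer has $\E\le C\ep$. It is therefore an interior point and a critical point, and it is subsonic by Lemma~\ref{lem:reg}.

Write $v^0=\rho e^{i\varphi}$. Along the path $\big((1+\la(\rho-1))e^{i\la\varphi},\la A^0\big)$, $0\le\la\le1$, we have $\E\le C\ep$. By \eqref{crude}, also $|I|\le C\ep$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Localization}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix $s\ge1$ satisfying \eqref{scond}, a number $\tau\in(0,1)$, and a Lipschitz function $\zeta:[0,\infty)\to[0,1]$ that vanishes near $0$. The \emph{transverse energy} is
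\[
K(v,A)=\frac12\int_Df^2\,(\Pi\nabla_Av,\nabla_Av),\qquad\Pi=\zeta(q)\,(\mathrm{Id}-\mathbf e\otimes\mathbf e).
\]
As functions of $x$, both $f$ and $\Pi$ are H\"older continuous uniformly in $\ep$. In this section $C$ does not depend on $s,\tau,\zeta$, while the rate of $o(1)$ may. Without arguments, $\E$, $K$ and $\PP$ refer to a given configuration $(v,A)$.

\subsection{Regularization}

Let $\bar v=v\min(1,2/|v|)$. Let $\xi$ be a smooth field on $\Ob$ with $|\xi|\le2$, equal to $2\nabla\dist(\cdot,\partial\Omega)$ near $\partial\Omega$. With a standard mollifier $\kappa$ supported in $B_1$, define
\[
w(y)=\int\bar v(T_zy)\,\kappa(z)\,dz,\qquad T_zy=y+\tau\big(z+\xi(\ep y)\big).
\]
For $y\in D$ and $|z|\le1$, the segment from $y$ to $T_zy$ lies in $D$, and $\nabla T_z=\mathrm{Id}+O(\ep)$. The map $w$ is smooth on $\overline D$, with $|w|\le2$ and $|\nabla w|\le C/\tau$.

\begin{lemma}\label{lem:moll}
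Replacing $v$ by $w$ increases each of $\E$, $K$ and $\E-K-s\PP$ by at most $(C\tau+o(1))\E$.
\end{lemma}

\begin{proof}
On $\{\rho=|v|>2\}$, truncation replaces $\rho$ by $2$ and preserves $g=j(v,A)/\rho^2$. So it lowers $\E$ and $K$. Since $\mathrm{Id}-\Pi\ge\mathbf e\otimes\mathbf e$, it lowers the density of $\E-K-s\PP$ by at least
\[
(\rho^2-4)\Big[\frac{f^2}2(g\cdot\mathbf e)^2-sf^3q\,|g\cdot\mathbf e|+\frac{f^4}4(\rho^2+2)\Big]\ge0 .
\]

Next, $\|w-\bar v\|_{L^2}\le C\tau\sqrt\E$, so mollification changes the potential energy by at most $C\tau\E$. By \eqref{Abounds}, $\|A\circ T_z-A\|_{L^2(D)}\le C\ep\sqrt\E$. Hence $\nabla_Aw$ differs from $\int(\nabla_A\bar v)\circ T_z\,\kappa(z)\,dz$ by at most $C\ep\sqrt\E$ in $L^2$. By Jensen's inequality and the continuity of $f$ and $\Pi$, the kinetic terms of $K$ and of $\E-K$ increase by at most $o(1)\E$. Finally, an integration by parts gives
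\[
\PP(w,A)-\PP(\bar v,A)=\int_DW\cdot\big(i(w-\bar v),\nabla(w+\bar v)\big)-\int_DW\cdot A\,(|w|^2-|\bar v|^2).
\]
Since $s|W|\le C$, the product of this quantity with $s$ is $O(\tau\E)$.
\end{proof}

\subsection{A ball construction}

A finite family of disjoint closed balls $B_i=\overline B(y_i,r_i)$ with $r_i\ge1$ is \emph{admissible} if each ball is contained in $D$ or centered on $\partial D$, and $|w|\ge1-\eta$ on $D\setminus\bigcup B_i$. We set
\[
\bar r=\sum_ir_i,\qquad\beta=\sum_ir_i\int_{\partial B_i\cap D}e(w).
\]
We use the growing balls of Jerrard \cite{Jer} and Sandier \cite{San} to make $\beta$ small.

\begin{lemma}\label{lem:balls}
For each $T\ge1$ there is $\Lambda=\Lambda(\tau,T)$ such that, if $\ep\Lambda\E$ is small, some admissible family satisfies $\bar r\le\Lambda\E$ and $\beta\le C\E/T$.
\end{lemma}

\begin{proof}
We have $\int_De(w)\le C\E$. If $|w(y)|<1-\eta$, then $\int_{B(y,1)\cap D}e(w)\ge c\tau^3$. Thus $\{|w|<1-\eta\}$ is covered by at most $C\tau^{-3}\E$ balls of radius $2$ centered in $D$. Label them as interior balls, and apply the following rules as long as possible. Each new ball contains the balls that it replaces.
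\begin{enumerate}
\item An interior ball of radius $r$ that meets $\partial D$ becomes a boundary ball, that is, one centered on $\partial D$, of radius $2r$.
\item Two interior balls that meet become an interior ball of radius $r_1+r_2$.
\item A boundary ball of radius $r_1$ and an interior ball of radius $r_2$ that meet become a boundary ball of radius $r_1+2r_2$.
\item Two boundary balls that meet become a boundary ball of radius $r_1+r_2+C_0\ep r_1r_2$.
\end{enumerate}
To justify (4), note that the ball of radius $r_1+r_2$ centered at $y=(r_1y_1+r_2y_2)/(r_1+r_2)$ contains both balls. The signed distance to $\partial D$ vanishes at $y_1$ and $y_2$, and its second derivatives are $O(\ep)$. Hence $\dist(y,\partial D)\le C_0\ep r_1r_2$, provided $\ep(r_1+r_2)$ is small.

Let $\omega(r)=(C_0\ep)^{-1}\log(1+C_0\ep r)$. Let $N$ be the sum of $2r$ over interior balls and of $\omega(r)$ over boundary balls. None of the rules increases $N$.

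When no rule applies, the family is admissible. We then let all radii grow by $\dot r=r$ until a rule applies again, and repeat. Rules are used only finitely often, and $\dot N\le N$ during growth. Up to time $T$ we therefore have $\bar r\le2N\le Ce^T\tau^{-3}\E=:\Lambda\E$. The spheres at different times are disjoint, so the integral of $\beta$ over the time interval $[0,T]$ is at most $\int_De(w)$. The family at a suitable time has the required properties.
\end{proof}

\subsection{Decomposition of the action}

Given an admissible family, let $\Phi_i$ be the chart at $y_i$, and let $\theta_i,f_i,q_i$ be the values of $\theta,f,q$ at $y_i$. Define
\[
w_i(z)=(w\circ\Phi_i)^{r_i}(z/f_i).
\]
Then $|w_i|\le2$, and $w_i$ is a unimodular constant outside $B_{3r_i}$.

\begin{prop}\label{prop:loc}
If $\ep\bar r\to0$, then
\begin{gather}
\sum_i\theta_if_iE(w_i)\le\E+\err,\qquad\sum_i\theta_if_i\,\zeta(q_i)E_\perp(w_i)\le K+\err,\label{loc1}\\
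\E-K-s\PP\ge\sum_i\theta_if_i\big(E-\zeta(q_i)E_\perp-sq_iP\big)(w_i)-\err,\label{loc2}
\end{gather}
where $\err=(C\tau+o(1))\E+C\beta+Cst\sqrt\ep\,\bar r^2(\E+\beta)^{1/2}$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:moll} we may work with $(w,A)$. We discard the magnetic energy, which is nonnegative. The potential $A$ is negligible in the balls, because
\begin{equation}\label{Aballs}
\sum_i\int_{B_i}|A|^2\le C\bar r^2\|A\|^2_{L^6}\le C(\ep\bar r)^2\E .
\end{equation}
Freeze $f$ and $\Pi$ at $y_i$, and use \eqref{chart} and \eqref{closure}. The contributions of $B_i\cap D$ to $\E$ and $K$ are then $\theta_if_iE(w_i)$ and $\theta_if_i\zeta(q_i)E_\perp(w_i)$, up to errors whose absolute values sum to at most $o(1)\E+C\beta$. This proves \eqref{loc1}.

Let $\psi_i$ be the function in \eqref{closure} associated with $w\circ\Phi_i$. The map equal to $w/|w|$ on $G=D\setminus\bigcup B_i$ and to $\exp(i\psi_i\circ\Phi_i^{-1})$ on $B_i\cap D$ is Lipschitz and unimodular. Since $D$ is simply connected, it has a global Lipschitz phase $\psi$. Subtract $\int_DW\cdot\nabla\psi=0$ from $\PP$. With $\rho=|w|$ and $g=\nabla\psi-A$, identity \eqref{jminus} gives
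\[
\PP(w,A)=\int_G(\rho^2-1)W\cdot g+\sum_i\int_{B_i\cap D}W\cdot\big((iw,\nabla w)-\nabla\psi\big)+\sum_i\int_{B_i\cap D}(1-\rho^2)W\cdot A .
\]
By \eqref{pointwise}, $s$ times the first term is at most the contribution of $G$ to $\E-K$. By \eqref{Aballs}, $s$ times the last term is $o(1)\E$.

In the middle term, change variables by $\Phi_i$ and freeze $W$. By \eqref{Wbounds}, \eqref{chart} and the Cauchy--Schwarz inequality, the total error is at most
\[
Ct(\ep\bar r)^{1/2}\sum_ir_i^{3/2}(\E+\beta)^{1/2}\le Ct\sqrt\ep\,\bar r^2(\E+\beta)^{1/2}.
\]
By \eqref{closure}, the frozen terms add up to $\sum_i\theta_i|W(y_i)|f_i^{-2}P(w_i)+O(\beta/s)$. Since $|W(y_i)|=f_i^3q_i$, this proves \eqref{loc2}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An isoperimetric inequality for weak currents}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $t\to0$ and $\hex/\lep\to\infty$. We write
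\[
L=|\log t|\le\lep,\qquad\BB_0=\frac{\pi^2\mm L^2}{2t}.
\]

\begin{prop}\label{prop:iso}
Uniformly for $c_1/t\le\E\le2\BB_0$, we have $\displaystyle\PP\le\frac{\E^2}{4\BB_0}+o(1)\E$.
\end{prop}

The proof uses the vortex approximation of Rom\'an. Let $\omega$ be a smooth, bounded, simply connected domain, and set
\[
F_\epsilon(u,A;\omega)=\frac12\int_\omega\Big(|\nabla_Au|^2+\frac{(1-|u|^2)^2}{2\epsilon^2}+|\curl A|^2\Big).
\]
Call a field $Y\in C^\infty(\overline\omega,\R^3)$ \emph{normal} if its tangential part vanishes on $\partial\omega$.

\begin{known}[{\cite[Theorem 1.1]{RomARMA}}]\label{thm:roman}
Let $n\ge1$. If $\epsilon$ is small and $F_\epsilon(u,A;\omega)\le|\log\epsilon|$, there are Lipschitz curves $\Gamma_k$ in $\overline\omega$, each closed or with both ends on $\partial\omega$, such that
\begin{gather*}
\pi\big(|\log\epsilon|-C\log|\log\epsilon|\big)\sum_k|\Gamma_k|\le F_\epsilon(u,A;\omega)+|\log\epsilon|^{-n},\\
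\Big|\int_\omega Y\cdot\mu(u,A)-2\pi\sum_k\int_{\Gamma_k}Y\Big|\le|\log\epsilon|^{-n}\|Y\|_{C^{0,1}}\quad\text{for all normal }Y.
\end{gather*}
Here $C$ and the threshold on $\epsilon$ depend only on $n$ and $\omega$.
\end{known}

The current constructed in \cite{RomARMA} is $2\pi$ times an integral polyhedral current without boundary in $\omega$. We have decomposed it into curves.

Suppose that $F_\epsilon=o(|\log\epsilon|)$, so that the total length tends to zero, and fix a normal $Y$. Then
\begin{equation}\label{curve}
\Big|\int_{\Gamma_k}Y\Big|\le\Big(\frac{|\curl Y(x_k)|}{\theta_k}+o(1)\Big)\frac{|\Gamma_k|^2}{4\pi}.
\end{equation}
Here $x_k$ is any point of $\Gamma_k$ and $\theta_k=1$ if the curve is closed. Otherwise $x_k$ is an endpoint and $\theta_k=\frac12$.

For a closed curve of length $\ell$, estimate \eqref{curve} follows by expanding $Y$ to first order, since the vector area of the curve is at most $\ell^2/4\pi$. An arc can be closed by a short geodesic of $\partial\omega$, along which $Y$ has no circulation. The vector area differs by $O(\ell^3)$ from that of the arc closed by its chord. The latter is at most $\ell^2/2\pi$, as one sees by reflecting the arc through the midpoint of the chord.

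Summing \eqref{curve} and taking $n=20$, we obtain
\begin{equation}\label{iso}
\Big|\int_\omega Y\cdot\mu(u,A)\Big|\le\Big(\max_{\overline\omega}\frac{|\curl Y|}{\theta_\omega}+o(1)\Big)\frac{F_\epsilon(u,A;\omega)^2}{2\pi^2|\log\epsilon|^2}+O(|\log\epsilon|^{-20}),
\end{equation}
where $\theta_\omega$ equals $1$ in $\omega$ and $\frac12$ on $\partial\omega$.

\begin{proof}[Proof of Proposition~\ref{prop:iso}]
Fix $\de>0$ and a sequence of configurations as in the statement. Note that $t\E\le CL^2$. It suffices to prove $\PP\le\E^2/4\BB_0+C\de\E$ along a subsequence. We may thus assume that one of the following two cases holds.

\step1{The case $\hex\ge\lep^7$}
Here $\ep\E\le CL^2/\hex\to0$. Apply Lemma~\ref{lem:balls} and Proposition~\ref{prop:loc} with $\zeta=0$, $\tau=\de$ and $s=T=1/\de$. The last term of $\err$ is at most
\[
Cs\Lambda^2\,(t\E)(\ep\E)^{1/2}\E\le Cs\Lambda^2L^3\hex^{-1/2}\E=o(\E).
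\]
Hence
\begin{equation}\label{pieces}
\PP\le\sum_i\theta_if_iq_iP(w_i)+C\de\E,\qquad\sum_i\theta_if_iE(w_i)\le(1+C\de)\E .
\end{equation}
We always have $|P(w_i)|\le Cr_i^{3/2}E(w_i)^{1/2}$. The pieces with $E(w_i)\le L^{-5}\E$ therefore contribute at most $C\Lambda^{3/2}t\E^2L^{-5/2}=o(\E)$ to the first sum.

There are at most $CL^5$ other pieces. Let $\ell=L^3/t$, so that $\log\ell\sim L$ and $3\bar r\le\ell$. The map $u(x)=w_i(\ell x)$ is constant outside $B_1$, and $F_{1/\ell}(u,0)=E(w_i)/\ell\le C/L$. Take a cut-off $\chi\in C_c^\infty(\R^3,[0,1])$ with $\chi=1$ on $B_1$ and $|x||\nabla\chi|\le\de$. Put $Y=\frac12\chi\,e_1\times x$. Then $|\curl Y|\le1+\de$ and $\int Y\cdot\mu(u,0)=\ell^{-2}P(w_i)$. By \eqref{iso}, on a ball containing the support of $\chi$,
\[
|P(w_i)|\le(1+2\de)\frac{E(w_i)^2}{2\pi^2L^2}+O(\ell^2L^{-20}).
\]
The remainders contribute $O(L^{-9}/t)=o(\E)$ to \eqref{pieces}. Since $q_i/(\theta_if_i)\le(1+o(1))t/\mm$, the main terms contribute at most
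\[
\frac{(1+3\de)\,t}{2\pi^2\mm L^2}\Big(\sum_i\theta_if_iE(w_i)\Big)^2\le(1+C\de)\frac{\E^2}{4\BB_0}.
\]

\step2{The case $\hex\le\lep^7$}
Here $L\sim\lep$. Return to the variable $x$ by setting $u(x)=v(x/\ep)$ and $\tilde A(x)=\ep^{-1}A(x/\ep)$. Put $\mu=\mu(u,\tilde A)$, $F=\ep\E$ and $\la=F/L$. Then $cL^{-8}\le\la\le CL/\hex\to0$. With $\epsilon=2\ep/\sqrt b$ and for disjoint sets $\omega_l\subset\Omega$,
\begin{equation}\label{weights}
\sum_l\big(\inf_{\omega_l}a\big)F_\epsilon(u,\tilde A;\omega_l)\le(1+o(1))F .
\end{equation}
The field $a\QL$ is smooth, divergence-free and tangent to $\partial\Omega$. As $\Omega$ is simply connected, $a\QL=\curl Y$ for some normal $Y$. By Proposition~\ref{prop:limit} and \eqref{close}, $W/t=a\QL+O(\sqrt\ep)$. Also $\|j(u,\tilde A)+\tilde A\|_{L^1(\Omega)}\le C\sqrt F$. Therefore
\begin{equation}\label{PY}
\ep\PP=\hex\Big(\int_\Omega Y\cdot\mu+o(\la^2)\Big).
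\end{equation}

Apply Theorem~\ref{thm:roman} in $\Omega$. The curves have total length at most $C\la$, so at most $C/\de$ of them are longer than $\de\la$. Along a subsequence, these converge to finitely many distinct points $x_l\in\Ob$.

If $x_l\in\Omega$, let $\tilde Y_l=Y-Y(x_l)$. If $x_l\in\partial\Omega$, let $\tilde Y_l$ be $Y$ minus the constant multiple of $\nabla\dist(\cdot,\partial\Omega)$ that equals $Y$ at $x_l$. In both cases $|\tilde Y_l|\le C|x-x_l|$ near $x_l$. Choose disjoint smooth simply connected domains $\omega_l\subset\Omega$ of diameter at most $\de$, each containing all points of $\Omega$ near $x_l$. Choose cut-offs $\chi_l$ with values in $[0,1]$ that equal $1$ near $x_l$ and satisfy $|x-x_l||\nabla\chi_l|\le\de$. We take their supports so small that $Y_l=\chi_l\tilde Y_l$ vanishes outside $\omega_l$ and is normal for $\omega_l$, with compact support in $\omega_l$ if $x_l\in\Omega$. Then $|\curl Y_l|\le|a\QL|(x_l)+C\de$.

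The field $Y'=Y-\sum_lY_l$ is normal for $\Omega$. Its curl is bounded by $C$ and vanishes near each $x_l$. By \eqref{curve}, the long curves contribute $o(\la^2)$ to $\int Y'\cdot\mu$, and the short ones at most $C\de\la^2$. For $Y_l$ we use \eqref{iso} in $\omega_l$. Together with \eqref{weights}, this gives
\[
\int_\Omega Y\cdot\mu\le\sum_l\frac{|a\QL|(x_l)}{\theta(x_l)}\,\frac{F_\epsilon(u,\tilde A;\omega_l)^2}{2\pi^2L^2}+C\de\la^2\le\Big(\frac1\mm+C\de\Big)\frac{\la^2}{2\pi^2}.
\]
By \eqref{PY}, $\PP\le(1+C\de)\E^2/4\BB_0$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The barrier}\label{sec:barrier}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now complete the proof of Theorem~\ref{thm:barrier}.

\begin{proof}
We shall show that
\begin{equation}\label{two}
\Delta_\ep/\ep\to\BB(t_0)\quad\text{if }t\to t_0\in(0,t_*),\qquad\Delta_\ep/\ep\sim\BB_0\quad\text{if }t\to0 .
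\end{equation}

Both upper bounds use the following transplantation. Fix $x_0\in\Ob$, and let $\Phi$ be the chart at $x_0/\ep$. Let $w$ be even in $z_3$ and equal to $1$ outside a ball $B_R$ with $\ep R\to0$. Define $v(\Phi(z))=w(f(x_0)z)$ near $x_0/\ep$, and $v=1$ elsewhere. By \eqref{Wbounds} and \eqref{chart},
\begin{equation}\label{transplant}
\E(v,0)=(1+o(1))\,\theta fE(w),\qquad\PP(v,0)=\theta fqP(w)+o(t)\int|(iw,\nabla w)|,
\end{equation}
where $\theta,f,q$ are evaluated at $x_0$. By Proposition~\ref{prop:meissner}, it is enough to construct paths that start at $(1,0)$.

\step1{Upper bound when $t\to t_0>0$}
Let $x_0$ be a minimum point of \eqref{defB}. Let $U$ be an axially symmetric ground state for $q_0=q_{t_0}(x_0)$, with $k$ and $V$ as in \eqref{dilation}. Fix $\la_1\in(1,1+k/V)$. First let $\la$ increase from $0$ to $\la_1$, with
\[
m^2=\frac{\la^2k}{k+(1-\la)V}.
\]
By \eqref{dilation}, $S_{q_0}(U_{\la,m})=k\la(2-\la)\le k$. Then keep $\la=\la_1$ and increase $m$. The action decreases to $-\infty$, and we stop when it equals $-1$.

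The factors $\la$, $m^2/\la$, $\la m^2$ and $m^2$ are bounded on this path. So we may replace $U$ by its closure at a large good radius $R$, with a uniformly small change of the action and the energy. We multiply the closure by a constant so that it equals $1$ at infinity. Its dilations then tend to $1$ in $H^1$ as $\la\to0$. Transplant this path, and let $R\to\infty$ slowly as $\ep\to0$. We obtain paths $\gamma_\ep$ in $H^1(D)\times\Hd$, from the Meissner solution to a point where $I\le-c$, such that
\begin{equation}\label{path}
\max_{\gamma_\ep}I\le\BB(t_0)+o(1),\qquad\max_{\gamma_\ep}\E\le M_1,
\end{equation}
with $M_1$ independent of $\ep$.

\step2{Lower bound when $t\to t_0>0$}
Fix $0<k<k'<\BB(t_0)$. By Lemma~\ref{lem:sigma}(c), there is $s\in(1,s_0]$ such that $\theta f\sigma(sq)>k'$ on $\Ob$ for small $\ep$. Choose $M$ with $(1-1/s)M>k$. Then choose $\underline q>0$ such that $\theta f\sigma(sq)>M+1$ wherever $q\le\underline q$, and take $\zeta=1$ on $[\underline q,\infty)$. Consider the set
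\[
\mathcal U=\{K\le k,\ \E\le M\}.
\]

Let $0<\de<\min(1,k'-k)$. If $\tau$ and $1/T$ are small, and then $\ep$ is small, Lemma~\ref{lem:balls} and Proposition~\ref{prop:loc} apply throughout $\mathcal U$ with $\err\le\de$. Every piece satisfies $E_\perp(w_i)\le\sigma(sq_i)$. This follows from the second inequality in \eqref{loc1} if $q_i\ge\underline q$, and from the first otherwise. By Lemma~\ref{lem:sigma}(a), every term of the sum in \eqref{loc2} is nonnegative. Hence $s\PP\le\E-K+\de$. As $\de$ is arbitrary,
\[
I\ge K+(1-1/s)(\E-K)-o(1)\ge\max\{K,(1-1/s)\E\}-o(1)\qquad\text{uniformly on }\mathcal U .
\]

In particular, a point of $\mathcal U$ with $I\le0$ has $\E=o(1)$. By Proposition~\ref{prop:meissner}, no point of $\mathcal U$ has less energy than the Meissner solution, which lies in $\mathcal U$. Every path in the definition of $\Delta_\ep$ must therefore leave $\mathcal U$. It does so at a point where $K=k$ or $\E=M$, and there $I\ge k-o(1)$. Letting $k\to\BB(t_0)$ proves the first half of \eqref{two}.

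\step3{Upper bound when $t\to0$}
Let $\Gamma$ be the unit circle in the plane $\{z_1=0\}$. Fix a smooth axially symmetric map $u:\R^3\setminus\Gamma\to\mathbb S^1$ that equals $1$ outside $B_2$ and whose phase near $\Gamma$ is the angle around $\Gamma$. Orient it so that the phase increases by $2\pi$ along the lines parallel to $e_1$ that pass through the disc bounded by $\Gamma$. For $R\ge1$, the ring $w_R(z)=u(z/R)\min\{1,\dist(z,R\Gamma)\}$ satisfies
\[
E(w_R)\le2\pi^2R\log R+CR,\qquad P(w_R)=2\pi^2R^2+O(R),\qquad\int|(iw_R,\nabla w_R)|\le CR^2 .
\]

Let $x_0$ attain $\mm$, and evaluate $\theta,f,q$ at $x_0$. Join $1$ to $w_1$ by a segment, and then increase $R$ up to $2L/q$. Since $\ep R\le CL/\hex\to0$, we can apply \eqref{transplant}. Along the segment $I$ is bounded. Afterwards,
\[
I\le2\pi^2\theta f\,(RL-qR^2)+o(\BB_0).
\]
The maximum of the right-hand side is $\pi^2\theta fL^2/(2q)+o(\BB_0)=(1+o(1))\BB_0$. At $R=2L/q$ it tends to $-\infty$.

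\step4{Lower bound when $t\to0$}
By Proposition~\ref{prop:iso},
\[
I\ge\E\Big(1-\frac\E{4\BB_0}-o(1)\Big)>0\qquad\text{for }c_1/t\le\E\le2\BB_0 .
\]
By Proposition~\ref{prop:meissner}, the Meissner solution thus minimizes $I$ on $\{\E\le2\BB_0\}$. Every path to a lower energy crosses $\{\E=2\BB_0\}$, where $I\ge(1-o(1))\BB_0$. This proves the second half of \eqref{two}.

\step5{Conclusion}
Let $t_n\to0$. By the first half of \eqref{two}, we can choose $\ep_n\to0$ so fast that $\hex=t_n/\ep_n$ satisfies $\hex\ge n|\log\ep_n|$ and $|\Delta_{\ep_n}/\ep_n-\BB(t_n)|\le1$. The second half then gives $\BB(t_n)\sim\BB_0$, which is assertion (a). Since $t$ converges along a subsequence of any sequence $\ep\to0$, the formula for $\Delta_\ep$ follows from \eqref{two}, (a), and the continuity of $\BB$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The critical nucleus}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

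We finally prove Theorem~\ref{thm:nucleus}. The mountain pass theorem gives a critical point, but no bound on $\E$ that is uniform in $\ep$. We obtain such a bound by confining the gradient flow, an idea used by Byeon and Jeanjean \cite{BJ} for semiclassical standing waves.

\begin{proof}
We work in $X=H^1(D,\C)\times\Hd$, with squared norm $\|v\|^2_{H^1(D)}+\ep^{-2}\|\nabla A\|^2_{L^2}$. The functionals $I$ and $\E$ are smooth on $X$. By gauge invariance, critical points of $I$ in $X$ are critical points of $GL_\ep$. By \eqref{Abounds}, the bound $\|v\|_{L^3(D)}\le C/\ep$, and the H\"older and Sobolev inequalities,
\begin{equation}\label{Elip}
\|\nabla\E\|_X\le C(M)\quad\text{on }\{\E\le M\},\text{ uniformly in }\ep .
\end{equation}
For fixed $\ep$, the set $\{\E\le M\}$ is bounded, and $\nabla I$ is the sum of an isomorphism and a compact map. So the Palais--Smale condition holds on this set. We pass to subsequences freely, and write $\BB=\BB(t_0)$.

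\step1{Profiles of almost critical points}
Consider a sequence $\ep\to0$ and configurations with $\E$ bounded and $\|\nabla I\|_X\to0$. Let $y_\ep$ be points that lie on $\partial D$ or whose distance to $\partial D$ diverges. Give them the weight $\frac12$ in the first case and $1$ in the second. Suppose that $\ep y_\ep\to x$, and let $\Phi_\ep$ be the chart at $y_\ep$.

The maps $v\circ\Phi_\ep(\cdot/f(y_\ep))$ converge weakly in $H^1_{\rm loc}(\R^3)$ to a finite energy map $U$, which we call a \emph{profile}. Since $A\to0$ in $L^6$ and $\Xi\to0$ uniformly, $U$ solves \eqref{TW} with $q=q_{t_0}(x)$. In the boundary case, it first solves the Neumann problem in a half-space parallel to $e_1$, and then its even extension solves \eqref{TW}.

A nonconstant profile has energy at least $\sigma(\max q_{t_0})>0$. So we can extract a maximal family of $N\ge0$ mutually diverging sequences $y^i_\ep$ with nonconstant profiles $U_i$. Every profile along points that diverge from all the $y^i_\ep$ is then a unimodular constant. Let $\theta_i$ be the weights, let $x_i=\lim\ep y_\ep^i$, and put $f_i=f_{t_0}(x_i)$ and $q_i=q_{t_0}(x_i)$. By lower semicontinuity,
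\[
\mathfrak d:=\lim\E-\sum_i\theta_if_iE(U_i)\ge0 .
\]
We claim that
\begin{equation}\label{bubbles}
\lim I\ge\sum_i\theta_if_iS_{q_i}(U_i)+c_0\,\mathfrak d .
\end{equation}

Fix $\tau$ small and $R$ large. Since profiles satisfy $|U|\le2$, the regularization $w$ converges in $C^1_{\rm loc}$, in the charts, to a shifted mollification of each profile. The $U_i$ are Lipschitz with $|U_i|\to1$ at infinity, and the remaining profiles are unimodular constants. Hence the balls $\overline B(y^i_\ep,R)$ are admissible for small $\ep$.

Apply \eqref{loc2} with $\zeta=0$ and $s=s_0$. Let $\ep\to0$ and then $\tau\to0$. The pieces $w_i$ converge to the closures $U_i^{f_iR}$, and the limit of $\beta$ is at most $CR\sum_i\int_{\partial B_{f_iR}}e(U_i)$. This bound tends to zero along some sequence $R\to\infty$. We obtain
\[
\lim(\E-s_0\PP)\ge\sum_i\theta_if_i(E-s_0q_iP)(U_i).
\]
Since $I=s_0^{-1}(\E-s_0\PP)+c_0\E+o(1)$, this proves \eqref{bubbles}.

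\step2{Almost critical points at the level of the barrier}
Suppose in addition that $I\to\BB$. We have $\theta_i\ge\theta(x_i)$ and $S_{q_i}(U_i)\ge\sigma(q_i)$, so each term of the sum in \eqref{bubbles} is at least $\BB$. There are thus two possibilities.
\begin{enumerate}
\item[(I)] $N=0$ and $\lim\E\le\BB/c_0$.
\item[(II)] $N=1$, $\mathfrak d=0$, $\theta_1=\theta(x_1)$, $x_1$ is a minimum point of \eqref{defB}, and $U_1$ is a ground state.
\end{enumerate}
In case (II), $q_1$ lies in a fixed compact subset of $(0,1/\sqrt2)$, and Lemma~\ref{lem:sigma}(b) bounds $E(U_1)$. In both cases $\lim\E\le M_0$, where $M_0$ does not depend on the assumed bound for $\E$.

Let $M=\max(M_0,M_1)$, with $M_1$ from \eqref{path}. Arguing by contradiction, we find $c_2>0$ such that, for small $\ep$,
\begin{equation}\label{shell}
\|\nabla I\|_X\ge c_2\quad\text{on }\{M+1\le\E\le M+2,\ |I-\BB|\le c_2\}.
\end{equation}

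\step3{Existence of the critical point}
Put $\ell_\ep=I(v^0,A^0)+\Delta_\ep/\ep$ and $\ell'_\ep=\max_{\gamma_\ep}I$. Then $\ell_\ep\le\ell_\ep'$, and both tend to $\BB$. We claim that, for small $\ep$, there is a critical point with $\E\le M+2$ and $\ell_\ep\le I\le\ell'_\ep$.

Suppose not. By the Palais--Smale condition, there is $\de\in(0,\ep)$ such that $\|\nabla I\|_X\ge\de$ on the set $\{\E\le M+2,\ \ell_\ep-\de\le I\le\ell'_\ep\}$. Deform $\gamma_\ep$ by the flow of the vector field
\[
-\chi(I)\,\frac{\nabla I}{1+\|\nabla I\|_X}.
\]
Here $\chi$ is Lipschitz with values in $[0,1]$, vanishes below $\ell_\ep-2\de$, and equals $1$ above $\ell_\ep-\de$. The endpoints of the path do not move.

Along a trajectory that moves, $I$ stays in $[\ell_\ep-2\de,\ell'_\ep]$, an interval of length $o(1)$. By \eqref{Elip} and \eqref{shell}, passing from $\E=M+1$ to $\E=M+2$ would lower $I$ by at least $c_2/C(M+2)$. So all trajectories stay in $\{\E\le M+2\}$. There $I$ decreases at a definite rate as long as $I\ge\ell_\ep-\de$. After a finite time, the whole path therefore lies below $\ell_\ep$. This contradicts the definition of $\Delta_\ep$.

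\step4{Identification of the limit}
Apply Step 2 to these critical points. By Lemma~\ref{lem:reg}, the convergence to profiles holds in $C^1_{\rm loc}$ in the variable $y$. In case (I), the same lemma shows that the critical point is subsonic. It is then the Meissner solution, by Lemma~\ref{lem:unique}. This is impossible, since $I\to\BB>0$.

So (II) holds. Take $x_0=x_1$, $x_\ep=\ep y^1_\ep$ and $U=U_1$, and let $O$ be the limit of the rotations in the charts. Assertion (b) follows from \eqref{close} and Lemma~\ref{lem:reg}. Assertion (a) follows because $|U|\to1$ at infinity and all other profiles are unimodular constants. If $x_0\in\partial\Omega$, then $\theta_1=\frac12$, which gives (c).
\end{proof}

\end{document}
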